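# Three-manifold groups are linear over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated 3-manifold group embeds in $\mathrm{SL}_n(\mathbb Z)$ for some $n$, and that every graph manifold group virtually embeds in $\mathrm{SL}_{13}(\mathbb Z)$. We also prove that every finitely generated 3-manifold group is virtually bi-orderable, and is virtually a discrete subgroup of $\mathrm{GL}_d(\mathbb R)$ for an absolute constant $d$.

## 1. Introduction

A *3-manifold group* is a finitely generated group that is the fundamental group of a connected 3-manifold. As in [PW1], a *graph manifold* is a compact connected orientable irreducible 3-manifold whose JSJ pieces are all Seifert fibered, and which is not itself a Seifert or Sol manifold.

### Previous results

Finitely generated virtually special groups virtually embed in right-angled Artin groups. They are therefore linear over $\mathbb Z$ [DJ] and virtually residually torsion-free nilpotent [DK]. Virtual specialness was proved for hyperbolic 3-manifolds by Agol and Wise [A2, W1], and for graph manifolds with boundary and mixed manifolds by Przytycki and Wise [PW1, PW2]. Liu [L] showed that a graph manifold group is virtually special exactly when the manifold admits a nonpositively curved metric. Many closed graph manifolds do not.

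Linearity over a field in this remaining case was proved recently by Wise [W2] and, independently, by Wu and Ye [WY]. Wise virtually embeds every closed graph manifold group in $\mathrm{GL}_5(\mathbb Q[u])$, and remarks that an embedding in some $\mathrm{SL}_n(\mathbb Z[u])$ can be arranged. Both proofs use transcendental parameters, and they give neither integrality nor discreteness. Such parameters cannot be removed in general: $\mathbb Z\wr\mathbb Z$ is linear over $\mathbb Z[u]$ but not over $\mathbb Z$.

Thurston asked whether all 3-manifold groups embed in $\mathrm{GL}_4(\mathbb R)$, and Button [Bu] showed that they do not. Whether some other fixed dimension suffices is Problem 3.37(b) of [K3]. For mixed manifolds, the dimensions obtained from cube complexes depend on the manifold, even after passing to finite covers.

Boyer, Rolfsen and Wiest [BRW] raised the question of virtual bi-orderability of 3-manifold groups and settled it for Seifert and Sol manifolds. Aschenbrenner and Friedl [AF] proved that graph manifold groups are virtually residually $p$ for each prime $p$.

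### New results

**Theorem A.** *Every 3-manifold group embeds in $\mathrm{SL}_n(\mathbb Z)$ for some $n$. Every graph manifold group has a finite-index subgroup that embeds in $\mathrm{SL}_{13}(\mathbb Z)$.*

**Theorem B.** *Every 3-manifold group is virtually bi-orderable. The fundamental group of a closed orientable 3-manifold is virtually residually torsion-free nilpotent if and only if no prime summand is a Sol manifold.*

**Theorem C.** *There is an absolute constant $d$ such that every 3-manifold group has a finite-index subgroup isomorphic to a discrete subgroup of $\mathrm{GL}_d(\mathbb R)$. One can take $d=122$ for closed orientable prime manifolds, and $d=30382$ in general.*

Thus both consequences of virtual specialness recalled above hold for all graph manifolds, including those that are not virtually special. In Theorem A, lens spaces show that $n$ must depend on the group. Theorem C answers the virtual form of [K3, Problem 3.37(b)]. We do not settle the form without finite covers.

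### Method

For graph manifolds we use the same two local ingredients as Wise [W2]: a modular representation of the base surface and a Heisenberg representation detecting the fiber. Faithfulness in [W2, WY] comes from Shalen's leading-coefficient method [Sh]; see also [DT]. We replace it by a positivity argument (Section 2). After passing to symmetric squares, the relevant matrix coefficients are sums of squares. Bending by a quadratic unipotent then produces no cancellation, and the bending parameter can be an integer.

An affine cocycle makes the local representations match over $\mathbb Z$ (Section 3). Deforming the resulting representation to a unipotent one gives residual nilpotence (Section 4). For Theorem C we match arbitrary hyperbolic cusp shapes in bounded dimension (Section 5).

We write $[a,b]=aba^{-1}b^{-1}$. The standard basis vectors are $\mathbf e_i$, and the matrix units are $E_{ij}$.

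## 2. Positive bending

Let $G$ act without inversions on a tree $\mathcal T$. Fix a vertex $o$ and a $G$-invariant orientation of the edges. Let $V$ be a free module of finite rank over a commutative ring $R$, and let $\rho:G\to \mathrm{GL}(V)$ be a representation.

*Bending data* consist of $u_e\in V$ and $\phi_e\in V^*$, for each edge $e$, such that
$$u_{ge}=\rho(g)u_e,\qquad \phi_{ge}=\phi_e\circ\rho(g)^{-1},\qquad \phi_e(u_e)=0 .$$
For $s\in R$ define a unipotent automorphism of $V\oplus R$ by
$$D_e(s)(x,z)=\Bigl(x+\bigl(2sz+s^2\phi_e(x)\bigr)u_e,\ \ z+s\,\phi_e(x)\Bigr).$$
Since $\phi_e(u_e)=0$, we have $D_e(s)D_e(s')=D_e(s+s')$. Conjugation by $\rho(g)\oplus1$ takes $D_e(s)$ to $D_{ge}(s)$.

Fix $t\in R$. For vertices $v,w$, let $D_t(v,w)$ be the product, from left to right, of the maps $D_e(\pm t)$ along the geodesic from $v$ to $w$. The sign is $+$ when the geodesic follows the orientation of $e$. Then $D_t(v,w)D_t(w,w')=D_t(v,w')$, so
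$$\rho_t(g)=D_t(o,go)\,(\rho(g)\oplus 1)\tag{1}$$
is a representation of $G$ on $V\oplus R$. It equals $\rho\oplus1$ on the stabilizer $G_o$.

**Proposition 2.1.** *Let $R=\mathbb R$, and suppose that:*

1. *$\phi_e(u_{e'})\ge0$ for all edges $e,e'$;*
2. *there is $\delta>0$ with $\phi_e(u_{e'})\ge\delta$ whenever $e\ne e'$ share a vertex;*
3. *$o$ has valence at least two, and $\rho|_{G_o}$ is faithful with discrete image.*

*Then $\rho_t$ is faithful with discrete image for all sufficiently large $t$.*

*Proof.* Fix distinct edges $e',e''$ at $o$. Put $x=u_{e'}+u_{e''}$ and $\psi=\phi_{e'}+\phi_{e''}$, and extend $\psi$ by zero on the last summand of $V\oplus\mathbb R$. Take $t>0$ with
$$\delta t^2\ge10,\qquad \delta^2t^2/2\ge\psi(x)+1 .$$
We show that
$$\psi\bigl(\rho_t(g)(x,0)\bigr)\ge\psi(x)+1\quad\text{whenever } go\neq o.\tag{2}$$
Together with hypothesis 3, this gives a neighborhood of the identity containing no $\rho_t(g)$ with $g\ne1$, which proves the proposition.

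Let $C$ be the set of nonnegative linear combinations of the vectors $u_e$. Every $\phi_e$ is nonnegative on $C$. Let $e_1,\dots,e_k$ be the edges of the geodesic from $go$ to $o$, in that order. With the signs given by (1), put
$$(x_0,z_0)=(\rho(g)x,0),\qquad (x_i,z_i)=D_{e_i}(\pm t)(x_{i-1},z_{i-1}),\qquad \nu_i=\phi_{e_i}(x_{i-1}).$$
Thus $(x_k,z_k)=\rho_t(g)(x,0)$. We claim that, for $1\le i\le k$,
$$x_{i-1}\in C,\qquad \nu_i\ge\delta,\qquad |z_{i-1}|\le t\nu_i/4.\tag{3}$$

For $i=1$ this holds because $x_0=u_{ge'}+u_{ge''}$, and $e_1$ differs from at least one of the edges $ge',ge''$ at $go$.

If (3) holds for $i$, then $\pm2tz_{i-1}+t^2\nu_i\ge t^2\nu_i/2$. Hence
$$x_i\in C+\tfrac12t^2\nu_i\,u_{e_i},\qquad |z_i|\le 5t\nu_i/4 .$$
If $i<k$, it follows that $\nu_{i+1}\ge\delta t^2\nu_i/2\ge5\nu_i$, which gives (3) for $i+1$. If $i=k$, then $\psi(u_{e_k})\ge\delta$ gives $\psi(x_k)\ge\delta^2t^2/2$. This proves (2). ∎

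We obtain hypothesis 1 from squares. Let $\mathrm{Sym}_m(R)$ be the module of symmetric $m\times m$ matrices, with $\mathrm{GL}_m(R)$ acting by $A\mapsto gAg^{\mathsf T}$. For a column $p$ and a row $\lambda$, put
$$p^{(2)}=pp^{\mathsf T},\qquad \lambda^{(2)}(A)=\lambda A\lambda^{\mathsf T},\qquad\text{so that}\qquad \lambda^{(2)}(p^{(2)})=(\lambda p)^2 .$$

Danciger, Guéritaud and Kassel [DGK] used invariant convex sets to show that free products preserve $\mathbb Z$-linearity. We need a version whose dimension is independent of the number of factors.

**Corollary 2.2.** *Let $G_1,\dots,G_k$ be discrete subgroups of $\mathrm{GL}_n(\mathbb R)$, and let $d=(n+1)(2n+3)+1$. Then $G=G_1*\dots*G_k$ is isomorphic to a discrete subgroup of $\mathrm{GL}_d(\mathbb R)$. If all $G_i$ lie in $\mathrm{GL}_n(\mathbb Z)$, then $G$ embeds in $\mathrm{GL}_d(\mathbb Z)$.*

*Proof.* Assume $k\geq2$. Write $G$ as a star of groups with trivial central vertex group. Let $o$ be a central vertex of the Bass–Serre tree, with edges $e_1,\dots,e_k$ leading to the vertices fixed by the $G_i$. The inclusions define $\sigma:G\to\mathrm{GL}_n(\mathbb R)$. Let $G$ act on $\mathbb R^n\oplus\mathbb R^n\oplus\mathbb R^2$ by $\sigma\oplus I\oplus I$, and let $\rho$ be the induced action on $\mathrm{Sym}_{2n+2}(\mathbb R)$. Put
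$$u_{e_i}=\sum_{r=1}^n(\mathbf e_r,\mathbf e_r,0)^{(2)}+\bigl(0,0,(1,i)^{\mathsf T}\bigr)^{(2)},\qquad
\phi_{e_i}=\sum_{r=1}^n(\mathbf e_r^{\mathsf T},-\mathbf e_r^{\mathsf T},0)^{(2)}+\bigl(0,0,(i,-1)\bigr)^{(2)},$$
and extend equivariantly. With the Euclidean norm on matrices,
$$\phi_{e_i}(u_{ge_j})=\|\sigma(g)-I\|^2+(i-j)^2 .$$
Up to translation, two distinct adjacent edges are either $e_i,e_j$ with $i\ne j$, or $e_i,ge_i$ with $1\ne g\in G_i$. Discreteness of the $G_i$ therefore gives hypothesis 2. Apply Proposition 2.1 with an integer $t$. ∎

## 3. Integral representations of graph manifold groups

**Lemma 3.1.** *Every closed graph manifold has a finite cover that is decomposed along incompressible tori into blocks $F_v\times S^1$ such that:*

- *(a) each $F_v$ is orientable of genus at least $3$, with a positive even number of boundary components;*
- *(b) on each torus $T$ of the decomposition, the fibers of the two adjacent blocks form a basis of $\pi_1T$;*
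- *(c) the dual graph is bipartite.*

*Proof.* By [PW1, §2] we may assume that the JSJ blocks are products $F_v\times S^1$, with $F_v$ orientable of positive genus. On a JSJ torus $T$, the two fibers $f,f'$ generate a subgroup of some finite index $b_T$. Put $\Lambda_T=\langle f^2,f'^2\rangle$. If $c$ is the boundary curve of the base on the side of $f$, then $\Lambda_T=\langle c^{2b_T},f^2\rangle$.

An orientable surface of positive genus has a finite cover with any prescribed degree over each boundary component, the degree being the same on all components of its preimage [PW1, Lemma 4.7]. Take such a cover of $F_v$ with degrees $2b_T$. By the Riemann–Hurwitz formula it has genus at least $2$. Its double cover dual to a nonseparating closed curve satisfies (a) and has the same boundary degrees.

Take the product of this surface with the double cover of $S^1$. In the resulting cover of the block, each boundary torus over $T$ corresponds to $\Lambda_T$. Take copies of these covers so that the total degree is the same over every block, glue them, and choose a component. This gives (a) and (b). A double cover of the dual graph, if needed, gives (c). ∎

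Put $\tau=I+E_{13}\in\mathrm{SL}_3(\mathbb Z)$. Suppose that $p$ is a primitive integer column and $\lambda$ is a primitive integer row with $\lambda p=0$. Then $I+p\lambda$ is conjugate to $\tau$ in $\mathrm{SL}_3(\mathbb Z)$: extend $p$ to a basis of $\ker\lambda$, add a vector on which $\lambda$ equals $1$, and adjust the sign of the middle vector. In particular $\tau^{-1}$ is conjugate to $\tau$.

Parabolic elements of $\mathrm{SL}_2(\mathbb Z)$ with different cusp widths are not conjugate, which obstructs gluing over $\mathbb Z$. The next lemma removes this obstruction.

**Lemma 3.2.** *Let $F$ be a compact orientable surface of genus $r\ge1$ with an even number $n\geq2$ of boundary components, and write*
$$\pi_1F=\Bigl\langle a_i,b_i,c_j\ \Big|\ \prod_{i=1}^r[a_i,b_i]\prod_{j=1}^nc_j\Bigr\rangle .$$
*There is a faithful representation $\beta:\pi_1F\to\mathrm{SL}_3(\mathbb Z)$ such that:*

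1. *each $\beta(c_j)$ is conjugate to $\tau$ in $\mathrm{SL}_3(\mathbb Z)$;*
2. *$\operatorname{tr}\beta(cc')\ne3$ whenever $c,c'$ do not commute and each is conjugate to some $c_j^{\pm1}$.*

*Proof.* Regard the interior of $F$ as a punctured surface. Push the two sides of the nonseparating curve $b_1$ out to two different punctures. This gives an annulus around $b_1$ with one ideal vertex on each side. Cut it into two ideal triangles, and extend to an ideal triangulation of the surface.

Gluing hyperbolic ideal triangles with zero shear gives a complete hyperbolic structure whose lifted triangulation is the Farey tessellation. So the holonomy embeds $\pi_1F$ in $\mathrm{PSL}_2(\mathbb Z)$. The curve $b_1$ crosses two triangles, turning once left and once right. Its holonomy is therefore conjugate to $\pm\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and has trace $\pm3$.

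Put $P=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The holonomy of $c_j$ is conjugate to $\pm P^{w_j}$, where the $w_j$ have a common sign and $|w_j|$ is the number of triangle corners at the $j$th puncture. Hence $\sum w_j=\pm6(2r-2+n)$, which is divisible by $12$.

The generators other than $c_n$ are a free basis. We can therefore lift the holonomy to $\gamma:\pi_1F\to\mathrm{SL}_2(\mathbb Z)$ with $\operatorname{tr}\gamma(b_1)=3$ and with $\gamma(c_j)$ unipotent for $j<n$. The abelianization $\mathrm{SL}_2(\mathbb Z)\to\mathbb Z/12$ sends $P$ to $1$ and $-I$ to $6$. Applying it to the surface relation shows that $\gamma(c_n)$ is unipotent too.

Let $p_j\in\mathbb Z^2$ be a primitive vector fixed by $\gamma(c_j)$. On the free group on all the generators, define a $\mathbb Z^2$-valued cocycle $z$ for the action $\gamma$ by $z(c_j)=p_j$, $z(a_1)=s$, and $z=0$ on the other generators. Its value on the relator is
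$$\bigl(I-\gamma(a_1b_1a_1^{-1})\bigr)s+s_0,$$
where $s_0\in\mathbb Z^2$ does not depend on $s$. The matrix here has determinant $2-\operatorname{tr}\gamma(b_1)=-1$. So we can choose $s\in\mathbb Z^2$ to make this value zero. Then
$$\beta=\begin{pmatrix}\gamma&z\\0&1\end{pmatrix}$$
is a faithful representation of $\pi_1F$.

We have $\gamma(c_j)-I=p_j\kappa_j$ for an integer row $\kappa_j$. Thus
$$\beta(c_j)-I=\begin{pmatrix}p_j\\0\end{pmatrix}\begin{pmatrix}\kappa_j&1\end{pmatrix}.$$
Both factors are primitive and $\kappa_jp_j=0$, which proves assertion 1. In assertion 2, $\gamma(c)$ and $\gamma(c')$ are nontrivial unipotents with different fixed lines, so $\operatorname{tr}\gamma(cc')\ne2$. ∎

### The construction

Let $M$ be a cover as in Lemma 3.1, and let $G=\pi_1M$. Color the blocks $0$ and $1$ according to (c). For use in Section 4 we work over an arbitrary commutative ring $R$.

The group of a block is $G_v=\pi_1F_v\times\langle f_v\rangle$. Present $\pi_1F_v$ as in Lemma 3.2. By (b), the fiber of the neighbor across the $j$th torus is $c_j^{\varepsilon_j}f_v^{k_j}$, with $\varepsilon_j=\pm1$ and $k_j\in\mathbb Z$.

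Define a representation $\eta_v$ of $G_v$ by upper unitriangular $3\times3$ matrices:
$$f_v\mapsto\tau,\qquad c_j\mapsto\tau^{-\varepsilon_jk_j},\qquad a_1\mapsto I+\Bigl(\sum_j\varepsilon_jk_j\Bigr)E_{12},\qquad b_1\mapsto I+E_{23},\tag{4}$$
with all other generators sent to $I$. The relations hold because $\tau$ is central in the unitriangular group and $[I+aE_{12},I+E_{23}]=I+aE_{13}$. This representation kills all the neighboring fibers.

Let $X_v(R)$ be the set of tuples $(A_i,B_i,h_j)\in\mathrm{SL}_3(R)^{2r+n}$ satisfying
$$\prod_{i=1}^r[A_i,B_i]\ \prod_{j=1}^n h_j\tau^{\varepsilon_j}h_j^{-1}=I.\tag{5}$$
Such a tuple defines $\beta_v:G_v\to\mathrm{SL}_3(R)$ by
$$a_i\mapsto A_i,\qquad b_i\mapsto B_i,\qquad c_j\mapsto h_j\tau^{\varepsilon_j}h_j^{-1},\qquad f_v\mapsto I .$$
Put $X(R)=\prod_vX_v(R)$, and fix $\xi\in X(R)$.

Let $\Pi$ be the path group of the graph of groups [Se, I.5]. It is generated by the groups $G_v$ and one letter $s_T$ for each torus $T$, subject to the relations that $s_T$ conjugates one copy of $\pi_1T$ to the other. The group $G$ is the subgroup represented by loops at a base vertex. The vertices of the Bass–Serre tree $\mathcal T$ are the cosets $\pi G_v$, where $\pi$ is represented by a path from the base vertex to $v$.

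For $i=0,1$ define $\sigma_i:\Pi\to\mathrm{SL}_3(R)$ as follows. Use $\eta_v$ on blocks of color $i$, and $\beta_v$ on the other blocks. Suppose $T$ separates a block $w$ of color $i$ from a block $v$, and is the $j$th torus of $v$. The basis $(f_w,f_v)$ of $\pi_1T$ is sent to $(\tau,I)$ by $\eta_w$, and to $(h_j\tau h_j^{-1},I)$ by $\beta_v$. So the edge relations hold if we send $s_T$ to $h_j$ or $h_j^{-1}$, according to its direction.

For a vertex $y=\pi G_v$ of color $i$, put
$$f_y=\pi f_v\pi^{-1},\qquad p_y=\sigma_i(\pi)\mathbf e_1,\qquad \lambda_y=\mathbf e_3^{\mathsf T}\sigma_i(\pi)^{-1}.$$
These do not depend on $\pi$, since $f_v$ is central in $G_v$ and $\eta_v$ fixes $\mathbf e_1$ and $\mathbf e_3^{\mathsf T}$. They are $G$-equivariant, and
$$\sigma_i(f_y)=I+p_y\lambda_y,\qquad\lambda_yp_y=0 .$$

Let $\rho$ be the action of $G$ through $(\sigma_0,\sigma_1)$ on $V=\mathrm{Sym}_3(R)\oplus\mathrm{Sym}_3(R)\cong R^{12}$. Orient each edge $e$ from its endpoint $y_0$ of color $0$ to its endpoint $y_1$ of color $1$, and set
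$$u_e=\bigl(p_{y_0}^{(2)},\,p_{y_1}^{(2)}\bigr),\qquad \phi_e(S_0,S_1)=\lambda_{y_0}^{(2)}(S_0)+\lambda_{y_1}^{(2)}(S_1).$$
If $e'$ has endpoints $y_0',y_1'$, then
$$\phi_e(u_{e'})=(\lambda_{y_0}p_{y_0'})^2+(\lambda_{y_1}p_{y_1'})^2.\tag{6}$$
In particular $\phi_e(u_e)=0$, so these are bending data. For $t\in\mathbb Z$, formula (1) gives
$$\rho_t^\xi:G\to\mathrm{SL}_{13}(R).$$
The construction commutes with ring homomorphisms $R\to R'$.

**Theorem 3.3.** *There are $\xi\in X(\mathbb Z)$ and $t\in\mathbb Z$ for which $\rho^\xi_t:G\to\mathrm{SL}_{13}(\mathbb Z)$ is faithful.*

*Proof.* By Lemma 3.2(1), we can choose $\xi$ so that each $\beta_v$ restricts on $\pi_1F_v$ to the representation of that lemma. We check the hypotheses of Proposition 2.1. Hypothesis 1 follows from (6).

For hypothesis 2, let $e\ne e'$ share a vertex $\pi G_v$. Let $y\ne y'$ be their other endpoints, of color $i$. The elements $\pi^{-1}f_y\pi$ and $\pi^{-1}f_{y'}\pi$ lie in $G_v$. Their projections $c,c'\in\pi_1F_v$ generate the stabilizers of two different boundary lines of the universal cover of $F_v$, so they do not commute. By Lemma 3.2(2),
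$$3+(\lambda_yp_{y'})(\lambda_{y'}p_y)=\operatorname{tr}\sigma_i(f_yf_{y'})=\operatorname{tr}\beta_v(cc')\ne3 .$$
Thus $\lambda_yp_{y'}$ is a nonzero integer, and (6) gives $\phi_e(u_{e'})\ge1$.

For hypothesis 3, the kernel of $\beta_v$ is $\langle f_v\rangle$, on which $\eta_v$ is injective. Also, $\mathrm{SL}_3(\mathbb Z)$ acts faithfully on $\mathrm{Sym}_3(\mathbb Z)$. So $\rho$ is faithful on vertex stabilizers. Its image is integral, hence discrete.

Any sufficiently large integer $t$ now works. ∎

## 4. Residual nilpotence

We keep the notation of the construction.

**Lemma 4.1.** *The affine variety $X(\mathbb C)$ is irreducible.*

*Proof.* It suffices to treat one factor $X_v$. We use the standard method of counting points over finite fields; compare [LS].

Let $Q=\mathrm{SL}_3(\mathbb F_q)$. The subgroup $\{I+aE_{13}+bE_{23}\}\cong\mathbb F_q^2$ normally generates $Q$, and $\mathrm{SL}_2(\mathbb F_q)$ permutes its nontrivial characters transitively. Hence every nontrivial irreducible character $\chi$ of $Q$ has degree at least $q^2-1$.

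By Frobenius's formula, the number of solutions of $\prod_{i=1}^r[A_i,B_i]=Z$ in $Q$ is
$$|Q|^{2r-1}\sum_\chi\frac{\chi(Z)}{\chi(1)^{2r-1}} .$$
Since $r\ge3$, the contribution of the nontrivial characters to the sum has absolute value at most
$$\sum_{\chi\ne1}\chi(1)^{2-2r}\le(q^2-1)^{-2r}\,|Q|\le q^8(q^2-1)^{-6}.$$
This tends to zero. Summing over the $h_j$ gives $|X_v(\mathbb F_q)|=(1+o(1))\,q^{m}$, where $m=8(2r+n-1)$.

By the Lang–Weil estimates, over each $\overline{\mathbb F}_p$ the variety $X_v$ has dimension $m$ and exactly one component of that dimension. By (5) it is a fiber of a morphism $\mathrm{SL}_3^{2r+n}\to\mathrm{SL}_3$, so every component has dimension at least $m$. Thus $X_v$ is geometrically irreducible modulo every prime. Geometric irreducibility of fibers is a constructible condition [EGA, 9.7.7], so $X_v(\mathbb C)$ is irreducible. ∎

**Theorem 4.2.** *If $M$ is a cover as in Lemma 3.1, then $G=\pi_1M$ is residually torsion-free nilpotent.*

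*Proof.* Let $R$ be the reduced coordinate ring of $X(\mathbb C)$. By Lemma 4.1 it is a Noetherian domain. Apply the construction to the tautological point of $X(R)$, with the integer $t$ of Theorem 3.3. The resulting representation $\widehat\rho:G\to\mathrm{SL}_{13}(R)$ is faithful, because it has a faithful specialization.

Let $\xi_0\in X(\mathbb C)$ be the point given in each factor by
$$A_1=I-\Bigl(\sum_j\varepsilon_j\Bigr)E_{12},\qquad B_1=I+E_{23},$$
with all other $A_i,B_i$ and all $h_j$ equal to $I$. At $\xi_0$, both $\sigma_0$ and $\sigma_1$ are upper unitriangular on all of $\Pi$. Hence $p_y=\mathbf e_1$ and $\lambda_y=\mathbf e_3^{\mathsf T}$ for every $y$, and $D_e(t)$ does not depend on $e$.

The geodesic from $o$ to $go$ has even length and its edges alternate in direction, so $D_t(o,go)=I$. Thus $\rho_t^{\xi_0}=\rho\oplus1$. This representation is unitriangular in a suitable basis.

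Let $\mathfrak m\subset R$ be the maximal ideal of $\xi_0$. The finite-dimensional complex vector space $(R/\mathfrak m^k)^{13}$ has a $G$-invariant filtration with quotients $(\mathfrak m^i/\mathfrak m^{i+1})^{13}$. Each quotient is a direct sum of copies of $\rho_t^{\xi_0}$. So $G$ acts on $(R/\mathfrak m^k)^{13}$ through a unitriangular group over $\mathbb C$, which is torsion-free nilpotent. By Krull's intersection theorem $\bigcap_k\mathfrak m^k=0$, so these actions separate the elements of $G$. ∎

## 5. Mixed manifolds in bounded dimension

**Theorem 5.1.** *Let $M$ be a closed oriented irreducible 3-manifold with at least one JSJ torus and at least one hyperbolic piece. Then a finite-index subgroup of $\pi_1M$ is isomorphic to a discrete subgroup of $\mathrm{GL}_{122}(\mathbb R)$.*

A *slope* on a torus $T$ is a complex line $\ell\subset H_1(T;\mathbb C)$. It is *rational* if it is spanned by a rational class. If $T$ is oriented, extend the intersection form complex-bilinearly. The slope spanned by $x$ is *positive* or *negative* according to the sign of the real number $\sqrt{-1}\;x\cdot\bar x$.

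We use three representations of $\pi_1T$:

- the trivial one-dimensional representation $\mathbf 1$;
- the representation $J(\ell)$ given by $g\mapsto\left(\begin{smallmatrix}1&\chi(g)\\0&1\end{smallmatrix}\right)$, where $\chi\in H^1(T;\mathbb C)$ has kernel $\ell$;
- the three-dimensional representation $U$ on $H_1(T;\mathbb C)\oplus\mathbb C$ given by $g(x,z)=(x+z[g],z)$.

The isomorphism class of $J(\ell)$ depends only on $\ell$. A finite cover of tori induces an isomorphism on complex homology, which we use to identify slopes. Under restriction to a finite cover, $J(\ell)$ and $U$ become $J(\ell)$ and $U$.

For a compact oriented 3-manifold $N$, the kernel of $H_1(\partial N)\to H_1(N)$ is isotropic for the intersection form. We use this fact twice below.

In the next two lemmas, $N$ is compact and oriented, with nonempty toral boundary and finite-volume hyperbolic interior. The first lemma is a standard consequence of Agol's theorem; compare the extension of boundary slopes in [PW2].

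**Lemma 5.2.** *Given a rational slope $\mu_T$ on each boundary torus $T$ of $N$, there are a finite cover $N'$ and a class $\alpha\in H^1(N';\mathbb Q)$ whose restriction to every boundary torus is nonzero and has the prescribed slope as its kernel.*

*Proof.* Let $\Lambda$ be the quotient of $\pi_1N$ by the $m$th powers of simple closed curves representing the slopes. By the orbifold form of Thurston's hyperbolic Dehn surgery theorem [T], for large $m$ this is the group of a closed hyperbolic 3-orbifold, and the image of each $\pi_1T$ contains an element $g_T$ of infinite order.

The group $\Lambda$ is virtually special [A2], hence virtually RFRS [A1]. In particular, each $g_T$ has a power that is nonzero in the rational first homology of some finite-index subgroup. Let $\Lambda'$ be a finite-index normal subgroup of $\Lambda$ contained in all these subgroups. Then every nontrivial power of a conjugate of $g_T$ that lies in $\Lambda'$ is nonzero in $H_1(\Lambda';\mathbb Q)$.

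Let $N'$ be the cover corresponding to the preimage of $\Lambda'$. Each of its finitely many boundary tori has nonzero image in $H_1(\Lambda';\mathbb Q)$, while its prescribed slope maps to zero. Pull back a generic element of $H^1(\Lambda';\mathbb Q)$. ∎

**Lemma 5.3.** *The manifold $N$ has a finite cover $N'$ such that the maps $H_1(T;\mathbb Q)\to H_1(N';\mathbb Q)$, for the boundary tori $T$ of $N'$, are injective and have pairwise distinct images.*

*Proof.* Apply Lemma 5.2 to two systems of slopes that differ on every torus, and take a common cover $N_1$. The boundary tori of $N_1$ inject in rational homology. This property persists in finite covers.

Choose rational slopes $\mu_T$ on $\partial N_1$ whose images in $H_1(N_1;\mathbb Q)$ are pairwise distinct lines. Apply Lemma 5.2 again to obtain $N'\to N_1$ and $\alpha$.

Suppose distinct boundary tori $T',T''$ of $N'$ have the same image $E$. The line $E\cap\ker\alpha$ projects to the chosen slope under $T'$, and also to the chosen slope under $T''$. So $T'$ and $T''$ cover the same torus $T$, say with degrees $d'$ and $d''$.

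For $x\in H_1(T;\mathbb Q)$, let $x',x''$ be the classes on $T',T''$ that project to $x$. They agree in $H_1(N';\mathbb Q)$, since $E$ injects into $H_1(N_1;\mathbb Q)$. But in $\partial N'$ we have
$$(x'-x'')\cdot(y'-y'')=\Bigl(\frac1{d'}+\frac1{d''}\Bigr)\,x\cdot y .$$
For a basis $x,y$ of $H_1(T;\mathbb Q)$ this is nonzero, contradicting isotropy. ∎

The next lemma realizes any number of cusp shapes at once, in dimension six.

**Lemma 5.4.** *Let $N'$ be as in Lemma 5.3, with boundary tori $T_1,\dots,T_k$. Let $S\subset\{1,\dots,k\}$, and let $\ell_j$ be a negative slope on $T_j$ for each $j\in S$. There is a representation $\theta:\pi_1N'\to\mathrm{GL}_6(\mathbb C)$ whose restriction to $\pi_1T_j$ is isomorphic to $J(\ell_j)\oplus U\oplus\mathbf 1$ for $j\in S$, and to $U\oplus U$ for $j\notin S$.*

*Proof.* Choose negative slopes $\ell_j$ for $j\notin S$ as well, and let $x_j$ span $\ell_j$. Put $H=H_1(N';\mathbb C)$ and $H_j=H_1(T_j;\mathbb C)\subset H$.

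First, the $x_j$ are linearly independent in $H$. Indeed, if the boundary class $x=\sum s_jx_j$ vanishes in $H$, then so does $\bar x$. Isotropy gives $\sum|s_j|^2\,x_j\cdot\bar x_j=0$. Since all the slopes are negative, every $s_j$ is zero.

Choose pairwise nonproportional vectors $v_1,\dots,v_k\in\mathbb C^2$, and put
$$K=\operatorname{span}\{x_j\otimes v_j: j\in S\}\subset H\otimes\mathbb C^2 .$$
We claim that $K\cap(H_i\otimes\mathbb C^2)$ equals $\mathbb C\,x_i\otimes v_i$ if $i\in S$, and is zero otherwise.

Suppose $\sum s_jx_j\otimes v_j\in H_i\otimes\mathbb C^2$. Its image in $(H/\mathbb Cx_i)\otimes\mathbb C^2$ has tensor rank at most one, because $H_i/\mathbb Cx_i$ is a line. By independence of the $x_j$, this rank is the dimension of the span of $\{v_j: j\ne i,\ s_j\ne0\}$. So there is at most one such index $j$. If there is one, then $x_j\in H_i$. Then also $\bar x_j\in H_i$, so $H_j=H_i$, contrary to Lemma 5.3. This proves the claim.

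The image of each $H_i\otimes\mathbb C^2$ in $(H\otimes\mathbb C^2)/K$ has dimension $3$ or $4$. A generic linear map $L:(H\otimes\mathbb C^2)/K\to\mathbb C^4$ is injective on all these images. Define $\theta$ on $\mathbb C^4\oplus\mathbb C^2$ by
$$\theta(g)(w,v)=\bigl(w+L([g]\otimes v),\ v\bigr).$$

Fix $i$, and complete $v_i$ to a basis $v_i,v'$ of $\mathbb C^2$. As a representation of $\pi_1T_i$, the space $\mathbb C^6$ is the direct sum of
$$L(H_i\otimes v_i)\oplus\mathbb Cv_i,\qquad L(H_i\otimes v')\oplus\mathbb Cv',$$
and a trivial complement inside $\mathbb C^4$. The second summand is $U$. The first is $J(\ell_i)$ if $i\in S$, and $U$ otherwise. ∎

*Proof of Theorem 5.1.* After passing to a double cover, we may assume that no JSJ piece is a twisted $I$-bundle over the Klein bottle. Then every Seifert piece has a hyperbolic base orbifold.

**Step 1: geometric representations.** Each piece $N$ has a representation $\pi_1N\to\mathrm{PSL}_2(\mathbb C)$ with discrete image and parabolic peripheral subgroups. For a hyperbolic piece, take the holonomy compatible with the orientation. For a Seifert piece, take the holonomy of a complete finite-area hyperbolic structure on the interior of the base.

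On a finite-index subgroup this lifts to a representation $\gamma$ in $\mathrm{SL}_2(\mathbb C)$ with unipotent peripheral subgroups. Indeed, the preimage in $\mathrm{SL}_2(\mathbb C)$ of the image is a finitely generated linear group. A principal congruence subgroup of odd residue characteristic contains no element of trace $-2$, and provides the lift.

On a boundary torus $T$ of $N$, the representation $\gamma$ restricts to $J(\ell)$ for a slope $\ell$, which we call the *inner slope*. The piece on the other side of $T$ determines the *outer slope* $\ell'$. For a Seifert piece, the inner slope is the fiber.

For a hyperbolic piece, the inner slope is positive for the boundary orientation. To see this, let $a,b$ be a positive basis of $H_1(T;\mathbb Z)$. The slope is spanned by $x=b-\zeta a$, where $\zeta$ is the cusp shape, and $\sqrt{-1}\;x\cdot\bar x=2\operatorname{Im}\zeta>0$. Consequently, outer slopes coming from hyperbolic neighbors are negative.

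**Step 2: matching along the tori.** Fix a rational slope $\mu_T$ on each JSJ torus with hyperbolic pieces on both sides. Define an $11$-dimensional representation of each JSJ torus group by
$$W_T=\begin{cases}J(\ell)\oplus J(\ell')\oplus J(\mu_T)\oplus U\oplus\mathbf 1\oplus\mathbf 1&\text{if both sides are hyperbolic},\\ J(\ell)\oplus J(\ell')\oplus U\oplus U\oplus\mathbf 1&\text{otherwise.}\end{cases}$$
This is symmetric in the two sides of $T$. We claim that each piece $N$ has a finite cover with an $11$-dimensional representation that has $\gamma$ as a direct summand and restricts to $W_T$ on every boundary torus over $T$. We construct the summands on finite covers and then pass to a common cover.

Suppose $N$ is hyperbolic. Apply Lemma 5.2 with the slope $\mu_T$ on tori facing hyperbolic pieces, and the rational slope $\ell'$ on tori facing Seifert pieces. This gives a representation $\omega=\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)$. Apply Lemmas 5.3 and 5.4 with the outer slopes on the tori facing hyperbolic pieces, to obtain $\theta$. Then $\gamma\oplus\omega\oplus\theta\oplus\mathbf 1$ has the required restrictions.

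Suppose $N$ is Seifert. Pass to a cover $F\times S^1$, where $F$ is orientable of positive genus with at least two boundary components. Each outer slope differs from the fiber $f$, so it is spanned by $[c_j]+k_j[f]$ for some $k_j\in\mathbb C$. Use formula (4) with $\varepsilon_j=1$ and $\tau^k=I+kE_{13}$. This gives a representation $\eta$ restricting to $J(\ell')\oplus\mathbf 1$ on each boundary torus. A generic linear map $H_1(F\times S^1;\mathbb C)\to\mathbb C^2$ is an isomorphism on the homology of each boundary torus. The corresponding action by translations is a three-dimensional representation $\upsilon$ restricting to $U$ on each of them. Take $\gamma\oplus\eta\oplus\upsilon\oplus\upsilon$. This proves the claim.

The profinite topology of $\pi_1M$ induces the full profinite topology on the group of each JSJ piece [WZ, Theorem A]. So $M$ has a finite regular cover $M'$ whose pieces cover the finite covers just chosen. The representations of adjacent pieces of $M'$ are isomorphic on their common torus. Choosing intertwiners gives
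$$\sigma:G=\pi_1M'\to\mathrm{GL}_{11}(\mathbb C),$$
whose restriction to each vertex stabilizer of the Bass–Serre tree has the corresponding $\gamma$ as a direct summand.

**Step 3: bending.** For a vertex $y$ in each $G$-orbit, fix such a summand $\mathbb C^2$ and a $G_y$-invariant complement. For an edge $e$ in each $G_y$-orbit of edges at $y$, choose $h\in G_e$ with $\gamma(h)\ne I$. Write
$$\gamma(h)=I+p\lambda,\qquad p\in\mathbb C^2,\quad\lambda=\det(p,\cdot),$$
and extend $\lambda$ by zero on the complement. Both $p$ and $\lambda$ are $G_e$-invariant. So these choices extend equivariantly to columns $p_{y,e}$ and rows $\lambda_{y,e}$, for all edges $e$ and endpoints $y\in e$.

Each $p_{y',e}$ lies in the image of $\sigma(h)-I$ for some $h\in G_e$, and each $\lambda_{y,e}$ is $G_e$-invariant. Hence
$$\lambda_{y,e}\,p_{y',e}=0\qquad\text{for all } y,y'\in e.\tag{7}$$

Distinct edges $e,e'$ at $y$ give parabolics with distinct fixed points in the discrete group $\gamma(G_y)$. They are simultaneously conjugate to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$, where $c=-\det(p_{y,e},p_{y,e'})^2\ne0$. The Shimizu–Leutbecher lemma gives $|c|\ge1$. Thus
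$$|\lambda_{y,e}\,p_{y,e'}|\ge1.\tag{8}$$

Let $V\cong\mathbb R^{121}$ be the space of Hermitian $11\times11$ matrices, with $\rho(g)A=\sigma(g)A\sigma(g)^*$. Put
$$u_e=\sum_{y\in e}p_{y,e}\,p_{y,e}^*,\qquad \phi_e(A)=\sum_{y\in e}\lambda_{y,e}\,A\,\lambda_{y,e}^* .$$
Then
$$\phi_e(u_{e'})=\sum_{y\in e,\ y'\in e'}|\lambda_{y,e}\,p_{y',e'}|^2 .$$
By (7) these are bending data. Hypothesis 1 of Proposition 2.1 is clear, and hypothesis 2 follows from (8).

Take $o$ to be a hyperbolic vertex. Then $\rho|_{G_o}$ contains the action of the holonomy on Hermitian $2\times2$ matrices, which is faithful and discrete because it realizes $\mathrm{PSL}_2(\mathbb C)\cong\mathrm{SO}^+(3,1)$. Proposition 2.1 now gives a discrete faithful representation of $G$ in dimension $122$. ∎

## 6. Proofs of Theorems A, B and C

### Prime manifolds

Let $M$ be closed, orientable and prime. We claim that $\pi_1M$ has a finite-index subgroup that

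1. is linear over $\mathbb Z$;
2. is isomorphic to a discrete subgroup of $\mathrm{GL}_{122}(\mathbb R)$;
3. is bi-orderable, and is residually torsion-free nilpotent unless $M$ is a Sol manifold.

These properties pass to subgroups, so they may be checked on different finite-index subgroups. Residually torsion-free nilpotent groups are bi-orderable. By geometrization (see [AFW]), the following cases are exhaustive.

- *The group is finite or virtually cyclic.* The claim is clear.

- *$M$ is an aspherical Seifert manifold.* A finite cover is an oriented circle bundle over a closed oriented surface $\Sigma$ of positive genus. Its group has a central element $f$ and the relation $\prod[a_i,b_i]=f^k$. It embeds in the product of $\pi_1\Sigma$ with the integer Heisenberg group, using $f\mapsto\tau$, $a_1\mapsto I+kE_{12}$, $b_1\mapsto I+E_{23}$ in the second factor. The group $\pi_1\Sigma$ is virtually special and is discrete in $\mathrm{GL}_3(\mathbb R)$. The claim follows.

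- *$M$ is a Sol manifold.* A finite-index subgroup is $\mathbb Z^2\rtimes_A\mathbb Z\subset\mathrm{SL}_3(\mathbb Z)$, where $A$ has positive irrational eigenvalues. An eigencovector of $A$ defines an invariant order on $\mathbb Z^2$, and hence a lexicographic bi-order on this subgroup.

- *$M$ is hyperbolic or mixed.* Properties 1 and 3 follow from virtual specialness [A2, PW2]. Property 2 follows from the holonomy in $\mathrm{SO}^+(3,1)$ or from Theorem 5.1.

- *$M$ is a graph manifold.* Apply Lemma 3.1 and Theorems 3.3 and 4.2.

### Closed orientable manifolds

The prime decomposition gives $\pi_1M=G_1*\dots*G_k$. Choose finite-index normal subgroups $G_i'\le G_i$ with the three properties above. By Kurosh's theorem, the kernel of $\pi_1M\to\prod G_i/G_i'$ is a free product of finitely many copies of the $G_i'$ and of $\mathbb Z$.

By Corollary 2.2, this kernel is linear over $\mathbb Z$. It is also isomorphic to a discrete subgroup of $\mathrm{GL}_d(\mathbb R)$, with $d=123\cdot247+1=30382$. Free products preserve bi-orderability [V] and residual torsion-free nilpotence [M]. So the kernel is bi-orderable, and it is residually torsion-free nilpotent if no summand is a Sol manifold.

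Conversely, suppose there is a Sol summand. Then every finite-index subgroup of $\pi_1M$ contains a group $\mathbb Z^2\rtimes_A\mathbb Z$ with $\det(A-I)\ne0$. Every term of the lower central series of this group contains a finite-index subgroup of $\mathbb Z^2$. So every homomorphism to a torsion-free nilpotent group kills $\mathbb Z^2$. This proves the second statement of Theorem B.

### The general case

By Scott's core theorem [Sc], a 3-manifold group is the fundamental group of a compact 3-manifold. A compact manifold with boundary is a retract of its double. Hence a subgroup of index at most two embeds in the group of a closed orientable 3-manifold. This proves Theorem C and the first statement of Theorem B.

It also shows that every 3-manifold group is virtually linear over $\mathbb Z$. Inducing a faithful integral representation from a finite-index subgroup gives a faithful integral representation of the whole group. Since $\mathrm{GL}_n(\mathbb Z)$ embeds in $\mathrm{SL}_{n+1}(\mathbb Z)$, the first statement of Theorem A follows.

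Finally, the double of a graph manifold with boundary is a closed graph manifold. So the second statement of Theorem A follows from Lemma 3.1 and Theorem 3.3. ∎
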